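# An isoperimetric entropy formula for the Ricci flow, and no local collapsing from the scalar curvature at one point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Perelman's entropy formula to functionals that are nonlinear in $|\nabla f|^2+R$, and find monotone quantities of linear growth in $|\nabla f|$. They yield a uniform isoperimetric inequality along every closed Ricci flow on a finite time interval, with no curvature assumption. We use it to show that Perelman's no local collapsing theorem needs a scalar curvature bound only at the centre of the ball.

## 1. Introduction

Throughout, $g(t)$ solves $\partial_tg=-2\operatorname{Ric}$ on a closed connected manifold $M$ of dimension $n\ge2$. We write $|\Omega|_t$ for volume, $|\partial\Omega|_t$ for boundary area, and $R_+=\max(R,0)$.

### Previous results

Perelman [P, §§3–4] proved that his entropy is monotone. He deduced that on a finite time interval a ball $B_t(x,r)$ of bounded radius has volume at least $\kappa r^n$ if $|\mathrm{Rm}|\le r^{-2}$ on the ball. This has been strengthened in several ways.

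* Perelman observed that $R\le r^{-2}$ on the ball suffices [KL, Remark 13.13]. Topping [T] replaced this by bounds on the averages of $|R|$ over concentric balls.
* Zhang [Z] and Ye [Y] proved a uniform $L^2$ Sobolev inequality for the energy $\int(4|\nabla\phi|^2+R\phi^2)$.
* Wang [W], Bamler [B1, Theorem 6.1], Jian [J] and Chan–Ma–Zhang [CMZ] localized the constants, and [CMZ] contains a local $L^2$ Sobolev inequality. These noncollapsing theorems still assume $R\le r^{-2}$ on the whole ball.
* In another direction, Huang–Peng [HP] used local entropy to extend pseudolocality to complete flows of unbounded curvature.

Less is known about isoperimetry. Tian–Zhang [TZ] proved a uniform isoperimetric inequality for the Kähler–Ricci flow on Fano manifolds, where the scalar curvature is bounded. Koirala [K] proved the sharp Gaussian isoperimetric inequality along a Ricci flow. That inequality concerns the conjugate heat kernel measures, not the Riemannian volume.

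### New results

**Theorem A (no local collapsing from one point).** *Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on $M$. There is $\kappa=\kappa(g(0),T)>0$ such that for all $x\in M$, $t\in[0,T)$ and $0<r\le\sqrt T$,*
$$R(x,t)\le r^{-2}\quad\Longrightarrow\quad |B_t(x,r)|_t\ge\kappa r^n .$$

Nothing is assumed about the curvature at any other point. In dimension three this can be deduced from the canonical neighbourhood theorem [P, §12], which has no analogue for general flows in higher dimensions. To my knowledge Theorem A is new for every $n\ge4$. A scale-invariant version is Theorem 5.4.

**Theorem B (uniform isoperimetric inequality).** *For the same flow there is $A=A(g(0),T)$ such that for every $t\in[0,T)$ and every compact smooth domain $\Omega\subset M$,*
$$|\Omega|_t^{\frac{n-1}n}\le A\Big(|\partial\Omega|_t+\int_\Omega\big(\sqrt{R_+}+1\big)\,dV_t\Big).$$
*Moreover, for $1\le p<n$ and Lipschitz $\phi$, with norms taken in $g(t)$,*
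$$\|\phi\|_{\frac{np}{n-p}}\le A\Big(\tfrac{p(n-1)}{n-p}\|\nabla\phi\|_p+\big\|(\sqrt{R_+}+1)\phi\big\|_p\Big).\tag{1.1}$$

The case $p=2$ is the finite-time inequality of Zhang and Ye, up to constants. The endpoint $p=1$ implies all the other cases. Theorem 4.1 gives a local version.

The power of $R_+$ is optimal. On a shrinking round sphere with $\Omega=M$, the inequality fails if $\sqrt{R_+}$ is replaced by $R_+^\alpha$ with $\alpha<1/2$.

Both theorems come from a new monotonicity formula. Let $\Phi$ be the standard normal distribution function, and let $I=\Phi'\circ\Phi^{-1}$ be the Gaussian isoperimetric profile.

**Theorem C (isoperimetric entropy).** *Let the flow be defined on $[a,b]$, and let $K\ge0$ be a constant with $R+K\ge0$. Let $u>0$ solve $-\partial_tu=\Delta u-Ru$, and put $w=e^{-f}=e^{-K(b-t)}u$.*

*(i) If $R+K>0$ and $1\le p\le2$, then*
$$\mathcal F_p(t)=\int_M\big(|\nabla f|^2+R+K\big)^{p/2}\,u\,dV_t$$
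*is nondecreasing.*

*(ii) If $u(\cdot,b)<1$, then $0<w<1$, and*
$$\mathcal B(t)=e^{K(b-t)}\int_M\sqrt{I(w)^2+2(t-a)\big(|\nabla w|^2+(R+K)w^2\big)}\;dV_t$$
*is nondecreasing.*

The case $p=2$ of (i) is Perelman's monotonicity of $\mathcal F$. The exact derivatives are given in (3.3) and (3.5).

The form of $\mathcal B$ is modelled on Bobkov's inequality [Bo] and its semigroup proof by Bakry–Ledoux [BL]. The passage from heat kernel bounds to isoperimetry follows an idea of Ledoux [L]. The argument in [K] uses the forward heat equation, for which the Ricci terms cancel. For the conjugate equation they do not, and the new point is that the scalar curvature under the square root absorbs them.

## 2. Quoted results

Let $H(x,t;y,s)$, $s<t$, be the heat kernel. Then $d\nu_{x,t;s}=H(x,t;\cdot,s)\,dV_s$ is a probability measure. The pointed Nash entropy is
$$\mathcal N_{x,t}(\tau)=-\int_M\log H(x,t;\cdot,t-\tau)\,d\nu_{x,t;t-\tau}-\frac n2\log(4\pi\tau)-\frac n2 .$$
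It is invariant under parabolic rescaling. We say that a flow has *entropy at least $-Y$* if $\mathcal N_{x,t}(\tau)\ge-Y$ whenever it is defined.

Recall that $(\partial_t-\Delta)R=2|\operatorname{Ric}|^2$. Hence $R(\cdot,t)\ge-n/(2\tau)$ if the flow exists on $[t-\tau,t]$. Besides this and Shi's local derivative estimates, we use the following five facts.

**(Q1)** ([P, §3], [B1, Proposition 5.2].) The function $\mathcal N_{x,t}(\tau)$ is nonincreasing in $\tau$ and is at least $\mu(g(t-\tau),\tau)$. So a flow on $[0,T)$ with $T<\infty$ has entropy at least
$$-Y_0:=\inf_{0<\tau\le T}\mu(g(0),\tau)>-\infty .$$

**(Q2)** ([B1, Theorem 7.1].) If $R\ge-n/\tau$ on $M\times[t-\tau,t]$, then
$$H(x,t;y,t-\tau)\le C_0(n)\,\tau^{-n/2}e^{-\mathcal N_{x,t}(\tau)}.$$

**(Q3)** ([B1, Theorem 4.1].) If $h$ solves the heat equation on $M\times(s,t]$ and $0<h<1$, then $|\nabla\Phi^{-1}(h)|\le(2(t-s))^{-1/2}$ at time $t$. In particular, for a Borel set $U$,
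$$\nu_{y,t;s}(U)\ge\frac12\quad\Longrightarrow\quad\nu_{x,t;s}(U)\ge\Phi\Big(-\frac{d_t(x,y)}{\sqrt{2(t-s)}}\Big).$$

**(Q4)** ([P, Lemma 8.3(a)].) If $\operatorname{Ric}\le(n-1)s^{-2}$ on $B_t(y,s)$ at time $t$, then outside that ball, in the barrier sense,
$$(\partial_t-\Delta)\,d_t(y,\cdot)\ge-\frac{5(n-1)}{3s}.$$

**(Q5)** (Fang–Li [FL, Theorem 1.12(b)], building on Bamler [B2].) Let the flow be defined on $[-4,0]$ and have entropy at least $-Y$. Call a point $y$ *$\delta$-regular* if $|\mathrm{Rm}|\le\delta^{-2}$ on $B_0(y,\delta)\times[-\delta^2,0]$. Then for $x\in M$ and $0<\delta\le1/8$,
$$\big|\{y\in B_0(x,1): y\text{ is not }\delta\text{-regular}\}\big|_0\le C(n,Y)\,\delta^{3/2}.$$

The theorem in [FL] bounds by $C\delta^{2-\epsilon}$ the volume of the set where the curvature radius is less than $\delta$, in any time slice of a unit ball for their spacetime distance $d^*$. Statement (Q5) is the case of a constant sequence of flows, with $\epsilon=1/2$ and $2\delta$ in place of $\delta$. Their ball contains $B_0(x,1)$, because $d^*\le d_0$ on the final time slice.

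Theorem C uses none of (Q1)–(Q5). Theorem B uses only (Q1) and (Q2).

## 3. The entropy formula

Let $u,w,f,K$ be as in Theorem C. Put
$$\rho=R+K,\qquad P=|\nabla f|^2+\rho,\qquad S=\operatorname{Ric}+\nabla^2f,\qquad Z=\nabla R-2\operatorname{Ric}(\nabla f).$$

**Proposition 3.1.** *For every smooth function $\Psi(t,f,P)$,*
$$\begin{aligned}\frac d{dt}\int_M\Psi u\,dV=\int_M\Big[&\Psi_t-P\Psi_f+|\nabla f|^2\Psi_{ff}+2|S|^2\Psi_P\\&+4S(\nabla f,\nabla f)\Psi_{fP}+\big(4|S(\nabla f)|^2-|Z|^2\big)\Psi_{PP}\Big]u\,dV,\end{aligned}\tag{3.1}$$
*where subscripts denote partial derivatives of $\Psi$.*

*Proof.* Write $\operatorname{div}_fX=\operatorname{div}X-\langle\nabla f,X\rangle$, so that $\int(\operatorname{div}_fX)\,u\,dV=0$. Set
$$L=-\partial_t-\Delta+2\nabla_{\nabla f}.$$
We have $-\partial_t(u\,dV)=\Delta u\,dV$. Hence every smooth function $\Theta$ on spacetime satisfies
$$-\frac d{dt}\int\Theta u\,dV=\int(-\partial_t\Theta+\Delta\Theta)\,u\,dV=\int(L\Theta)\,u\,dV,\tag{3.2}$$
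where in the last step we subtracted $2\operatorname{div}_f\nabla\Theta$.

Since $-\partial_tf=\Delta f-|\nabla f|^2+\rho$, we have $Lf=P$. Bochner's formula and the evolution of $R$ give
$$L|\nabla f|^2=-2|\nabla^2f|^2-4\operatorname{Ric}(\nabla f,\nabla f)+2\langle\nabla f,\nabla R\rangle,$$
$$LR=-2\Delta R-2|\operatorname{Ric}|^2+2\langle\nabla f,\nabla R\rangle.$$
By the contracted Bianchi identity,
$$\operatorname{div}_fZ=\Delta R-2\langle\nabla f,\nabla R\rangle-2\langle\operatorname{Ric},\nabla^2f\rangle+2\operatorname{Ric}(\nabla f,\nabla f).$$
Combining these three identities gives
$$LP=-2|S|^2-2\operatorname{div}_fZ.$$
Directly from the definitions, $\nabla P=Z+2S(\nabla f)$.

By the chain rule,
$$\begin{aligned}L\Psi={}&-\Psi_t+P\Psi_f-2\big(|S|^2+\operatorname{div}_fZ\big)\Psi_P\\&-|\nabla f|^2\Psi_{ff}-2\langle\nabla f,\nabla P\rangle\Psi_{fP}-|\nabla P|^2\Psi_{PP}.\end{aligned}$$
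Integration by parts against $u\,dV$ replaces $-2\Psi_P\operatorname{div}_fZ$ by $2\langle\Psi_{fP}\nabla f+\Psi_{PP}\nabla P,Z\rangle$. The coefficient of $\Psi_{fP}$ then becomes
$$2\langle\nabla f,Z-\nabla P\rangle=-4S(\nabla f,\nabla f),$$
and the coefficient of $\Psi_{PP}$ becomes
$$2\langle\nabla P,Z\rangle-|\nabla P|^2=|Z|^2-4|S(\nabla f)|^2.$$
Now (3.2) gives (3.1). ∎

Perelman's formulas are cases in which $\Psi$ is affine in $P$. Take $K=0$. Then $\Psi=P$ gives his formula for $\mathcal F$. The choice $\Psi=\tau P+f-\frac n2\log(4\pi\tau)-n$ with $\tau_t=-1$ gives his formula for $\mathcal W$, because $\int Pu\,dV=\int(\operatorname{tr}S)u\,dV$.

### Proof of Theorem C(i)

With $\Psi=P^{p/2}$, formula (3.1) reads
$$\frac{d\mathcal F_p}{dt}=p\int_MP^{\frac p2-1}\Big[|S|^2-(2-p)\frac{|S(\nabla f)|^2}P+(2-p)\frac{|Z|^2}{4P}\Big]u\,dV.\tag{3.3}$$
The bracket is nonnegative, since $|\nabla f|^2\le P$ and $0\le2-p\le1$. ∎

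### Proof of Theorem C(ii)

We have $-\partial_tw=\Delta w-\rho w$ with $\rho\ge0$. So $0<w<1$ by the maximum principle.

For $f>0$ define $J(f)=e^fI(e^{-f})$ and $m=JJ'$. We claim that
$$J'>0,\qquad m<1,\qquad m'=(J')^2+m-1.\tag{3.4}$$
Let $\xi$ be a standard normal variable, and define $z$ by $e^{-f}=\mathbb P(\xi>z)$. Then
$$J=e^f\Phi'(z)=\mathbb E(\xi\mid\xi>z),\qquad\frac{df}{dz}=J,\qquad\frac{dJ}{dz}=J(J-z).$$
Thus $J'=J-z>0$ and $J''=J'-1/J$. This gives the first and third claims. Since $\mathbb E(\xi^2\mid\xi>z)=1+zJ$, we also have
$$1-m=1+zJ-J^2=\operatorname{Var}(\xi\mid\xi>z)>0.$$

Put $\sigma=t-a$ and $\Psi=(J(f)^2+2\sigma P)^{1/2}$. Then $\mathcal B=\int\Psi u\,dV$, and
$$\Psi_t=\frac P\Psi,\qquad\Psi_f=\frac m\Psi,\qquad\Psi_P=\frac\sigma\Psi,$$
$$\Psi_{ff}=\frac{m'}\Psi-\frac{m^2}{\Psi^3},\qquad\Psi_{fP}=-\frac{\sigma m}{\Psi^3},\qquad\Psi_{PP}=-\frac{\sigma^2}{\Psi^3}.$$
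By (3.4),
$$(1-m)P+m'|\nabla f|^2=(1-m)\rho+(J')^2|\nabla f|^2.$$
Set
$$Q=2\sigma|S|^2+(J')^2|\nabla f|^2,\qquad X=2\sigma S(\nabla f)+m\nabla f.$$
Substituting in (3.1) gives
$$\frac{d\mathcal B}{dt}=\int_M\frac1\Psi\Big[(1-m)\rho+\Big(Q-\frac{|X|^2}{\Psi^2}\Big)+\frac{\sigma^2|Z|^2}{\Psi^2}\Big]u\,dV.\tag{3.5}$$
By the Cauchy–Schwarz inequality,
$$|X|^2\le\Big(\sqrt{2\sigma}|S|\cdot\sqrt{2\sigma}|\nabla f|+J'|\nabla f|\cdot J\Big)^2\le Q\big(2\sigma|\nabla f|^2+J^2\big)\le Q\Psi^2 .$$
So each of the three terms in (3.5) is nonnegative. ∎

## 4. The isoperimetric inequality

**Theorem 4.1.** *Let the flow be defined on $[t-2r^2,t]$. Let $U\subset M$ be open, and suppose that $\mathcal N_{x,t}(r^2)\ge-Y$ for all $x\in U$. Then every compact smooth domain $\Omega\subset U$ satisfies*
$$|\Omega|_t^{\frac{n-1}n}\le C(n)e^{Y/n}\Big(|\partial\Omega|_t+\int_\Omega\big(\sqrt{R_+}+r^{-1}\big)dV_t\Big).\tag{4.1}$$
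*Every Lipschitz function $\phi$ with compact support in $U$ satisfies*
$$\|\phi\|_{\frac n{n-1}}\le C(n)e^{Y/n}\int_M\Big(|\nabla\phi|+\big(\sqrt{R_+}+r^{-1}\big)|\phi|\Big)dV_t.\tag{4.2}$$

*Proof.* Put $K=n/(2r^2)$, so that $R+K\ge0$ on $[t-r^2,t]$. Put $D=C_0e^Y$. By (Q1) and (Q2),
$$H(x,t;y,t-\tau)\le D\tau^{-n/2}\qquad(x\in U,\ y\in M,\ 0<\tau\le r^2).\tag{4.3}$$

Let $\ell=(4D|\Omega|_t)^{1/n}$. If $\ell>r$, then
$$|\Omega|_t^{\frac{n-1}n}=(4D)^{1/n}\frac{|\Omega|_t}\ell\le(4D)^{1/n}\frac{|\Omega|_t}r,$$
and (4.1) holds. So assume $\ell\le r$, and set $a=t-\ell^2$ and $b=t$.

Choose smooth functions $\phi_j:M\to(0,1)$ with
$$\phi_j\to1_\Omega\ \text{ almost everywhere},\qquad\int|\nabla\phi_j|\,dV_t\to|\partial\Omega|_t.$$
Let $u_j$ solve the conjugate heat equation with $u_j(\cdot,t)=\phi_j$. Let $w_j$, $f_j$ and $\mathcal B_j$ be the corresponding quantities in Theorem C.

The kernel $H(\cdot,t;\cdot,a)$ is bounded. So, uniformly in $y$,
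$$u_j(y,a)\longrightarrow\int_\Omega H(x,t;y,a)\,dV_t(x).$$
By (4.3) the limit is at most $D\ell^{-n}|\Omega|_t=1/4$. For large $j$ we therefore have $w_j\le u_j\le1/2$ at time $a$. Since $J$ is increasing, $J(f_j)\ge J(\log2)=\sqrt{2/\pi}$ at that time. The mass of $u_j$ is constant in time, so
$$\mathcal B_j(a)=\int J(f_j)\,u_j\,dV_a\ge\sqrt{\frac2\pi}\int\phi_j\,dV_t .$$

At the other end of the interval,
$$\mathcal B_j(t)\le\int I(\phi_j)\,dV_t+\sqrt2\,\ell\int\Big(|\nabla\phi_j|+\sqrt{R+K}\,\phi_j\Big)dV_t .$$
The first integral tends to zero by dominated convergence, because $I$ extends continuously to $[0,1]$ with $I(0)=I(1)=0$. Theorem C(ii) gives $\mathcal B_j(a)\le\mathcal B_j(t)$. Letting $j\to\infty$, we obtain
$$\frac{|\Omega|_t}\ell\le\sqrt\pi\Big(|\partial\Omega|_t+\int_\Omega\sqrt{R+K}\,dV_t\Big).$$
Since $\sqrt{R+K}\le\sqrt{R_+}+\sqrt{n/2}\,r^{-1}$, this proves (4.1).

For (4.2), replace $\phi$ by $|\phi|$ and approximate, so that $\phi$ is smooth and nonnegative. Minkowski's inequality gives
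$$\|\phi\|_{\frac n{n-1}}\le\int_0^\infty|\{\phi\ge\lambda\}|_t^{\frac{n-1}n}\,d\lambda .$$
Apply (4.1) at the regular values $\lambda$, and use Sard's theorem and the coarea formula. ∎

### Proof of Theorem B

For $t\ge T/2$, apply Theorem 4.1 with $U=M$, $r=\sqrt T/2$ and $Y=Y_0$ from (Q1). For $t\le T/2$ the metrics $g(t)$ are uniformly equivalent to $g(0)$, so the ordinary isoperimetric and $W^{1,1}$ Sobolev inequalities of $g(0)$ suffice. This proves the isoperimetric inequality and the case $p=1$ of (1.1).

For $1<p<n$, put $q=np/(n-p)$ and $\gamma=p(n-1)/(n-p)$. Apply the case $p=1$ to $|\phi|^\gamma$. Since $(\gamma-1)p/(p-1)=q$, Hölder's inequality gives
$$\|\phi\|_q^\gamma\le A\,\|\phi\|_q^{\gamma-1}\Big(\gamma\|\nabla\phi\|_p+\big\|(\sqrt{R_+}+1)\phi\big\|_p\Big).$$
This is (1.1). ∎

## 5. No local collapsing from one point

We show that if $R$ is small at the centre of a ball, then the term $\int\sqrt{R_+}$ in (4.2) is small on that ball. At regular points this follows because $R$ is a supersolution of the heat equation. The remaining points are handled by (Q5).

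The first lemma is known (compare [B1, Proposition 9.5]). We include the short proof.

**Lemma 5.1.** *Suppose that $|\mathrm{Rm}|(\cdot,t)\le s^{-2}$ on $B_t(y,s)$ for every $t\in[-s^2,0]$. Then, with $C_1=4n+6$,*
$$\nu_{y,0;-s^2}\big(B_{-s^2}(y,C_1s)\big)\ge\tfrac12 .$$

*Proof.* Choose a smooth function $\chi$ with $\chi=0$ on $[0,2s]$, $\chi'=1$ on $[3s,\infty)$, and $0\le\chi''\le2/s$. By (Q4), the function $\psi(\cdot,t)=\chi(d_t(y,\cdot))$ satisfies $(\partial_t-\Delta)\psi\ge-2n/s$ in the barrier sense.

Compare $\psi$ with the solution of the heat equation that has the same values at time $-s^2$. The maximum principle gives
$$\int\psi(\cdot,-s^2)\,d\nu_{y,0;-s^2}\le\psi(y,0)+2ns=2ns .$$
Since $\chi(d)\ge d-3s$, we get $\int d_{-s^2}(y,\cdot)\,d\nu_{y,0;-s^2}\le(2n+3)s$. Markov's inequality finishes the proof. ∎

**Lemma 5.2.** *For $\delta,\eta\in(0,1)$ there is $\varepsilon=\varepsilon(n,\delta,\eta)\in(0,1)$ with the following property. Suppose that $R\ge-\varepsilon$ on $M\times[-1,0]$ and $R(x,0)\le\varepsilon$. Then $R(y,0)\le\eta^2$ at every $\delta$-regular point $y\in B_0(x,1)$.*

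*Proof.* Suppose that $y\in B_0(x,1)$ is $\delta$-regular and $R(y,0)>\eta^2$.

On $B_0(y,\delta)\times[-\delta^2,0]$ we have $\Lambda^{-2}g(0)\le g(t)\le\Lambda^2g(0)$ for some $\Lambda=\Lambda(n)\ge1$. Hence, for these times,
$$B_t(y,s')\subset B_0(y,\Lambda s')\qquad\text{whenever }\Lambda s'\le\delta .$$
Shi's estimates give $|\nabla R|\le C(n)\delta^{-3}$ and $|\partial_tR|\le C(n)\delta^{-4}$ on $B_0(y,\delta/2)\times[-\delta^2/2,0]$. We can therefore choose $s=s(n,\delta,\eta)>0$ so small that $\Lambda C_1s\le\delta/2$ and
$$R(\cdot,-s^2)\ge\eta^2/2\qquad\text{on }U:=B_{-s^2}(y,C_1s).$$

Lemma 5.1 applies at this scale and gives $\nu_{y,0;-s^2}(U)\ge1/2$. Since $d_0(x,y)<1$, (Q3) gives
$$\nu_{x,0;-s^2}(U)\ge\beta:=\Phi\Big(-\frac1{\sqrt2\,s}\Big)>0 .$$
The function $R+\varepsilon$ is a nonnegative supersolution of the heat equation. Thus
$$2\varepsilon\ge R(x,0)+\varepsilon\ge\int\big(R(\cdot,-s^2)+\varepsilon\big)\,d\nu_{x,0;-s^2}\ge\frac{\beta\eta^2}2 .$$
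The number $\beta$ depends only on $n,\delta,\eta$. Taking $\varepsilon=\beta\eta^2/8$ gives a contradiction. ∎

**Proposition 5.3.** *For $Y\ge0$ and $\eta\in(0,1)$ there is $\varepsilon=\varepsilon(n,Y,\eta)\in(0,1)$ with the following property. Let the flow be defined on $[-4,0]$ and have entropy at least $-Y$. If $R\ge-\varepsilon$ on $M\times[-1,0]$ and $R(x,0)\le\varepsilon$, then*
$$\int_{B_0(x,1)}\sqrt{R_+}\,dV_0\le\eta\,\big(1+|B_0(x,1)|_0\big).$$

*Proof.* Let $E_\delta$ be the set of points of $B_0(x,1)$ that are not $\delta$-regular. These sets decrease as $\delta$ decreases. They are empty for small $\delta$, because the flow is smooth and $M$ is compact.

At a $\delta$-regular point we have $\sqrt{R_+}\le n/\delta$. For $\delta\le1/8$, decompose $E_\delta$ into the sets $E_{2^{-k}\delta}\setminus E_{2^{-k-1}\delta}$, $k\ge0$. Then (Q5) gives
$$\int_{E_\delta}\sqrt{R_+}\,dV_0\le\sum_{k\ge0}\frac{n\,2^{k+1}}\delta\,C(n,Y)\,(2^{-k}\delta)^{3/2}\le C'(n,Y)\,\delta^{1/2}.\tag{5.1}$$
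Fix $\delta=\delta(n,Y,\eta)$ so that the right side is at most $\eta$. Take $\varepsilon$ from Lemma 5.2. Then $\sqrt{R_+}\le\eta$ on $B_0(x,1)\setminus E_\delta$, and the proposition follows. ∎

This step is the reason we need the $L^1$ Sobolev inequality. The same argument with the $L^2$ inequality would require (5.1) with $R_+$ in place of $\sqrt{R_+}$. The corresponding series diverges, even with the exponent $2-\epsilon$ of [FL].

**Theorem 5.4.** *Let the flow be defined on $[t-4r^2,t]$ and have entropy at least $-Y$. If $R(x,t)\le r^{-2}$, then*
$$|B_t(x,r)|_t\ge\kappa(n,Y)\,r^n,\qquad\text{where }\kappa(n,Y)>0 .$$

*Proof.* Translate and rescale so that $t=0$ and $r=1$. Then $R\ge-n/2$ on $M\times[-1,0]$. Write
$$v(s)=s^{-n}|B_0(x,s)|_0 .$$
As $s\to0$, $v(s)$ tends to the volume $\omega_n$ of the Euclidean unit ball.

Let $A_1=C(n)e^{Y/n}$ be the constant in (4.2), with $U=M$ and $r=1$. Fix $\theta=\theta(n,Y)$ such that
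$$0<\theta<\min(1,\omega_n),\qquad2^{1-n}\theta^{\frac{n-1}n}\ge5A_1\theta.\tag{5.2}$$
Let $\varepsilon$ be given by Proposition 5.3 with $\eta=\theta$, and put $s_0=\sqrt{\varepsilon/n}<1$.

For $0<s\le s_0$, the rescaled flow $s^{-2}g(s^2t')$, $t'\in[-4,0]$, satisfies the hypotheses of Proposition 5.3. Scaling back gives
$$\int_{B_0(x,s)}\sqrt{R_+}\,dV_0\le\theta\,s^{n-1}\big(1+v(s)\big).$$

Apply (4.2) to a function $0\le\phi\le1$ that equals $1$ on $B_0(x,s/2)$, vanishes outside $B_0(x,s)$, and satisfies $|\nabla\phi|\le2/s$. After division by $s^{n-1}$ we get
$$2^{1-n}\,v(s/2)^{\frac{n-1}n}\le A_1\Big(2v(s)+\theta\big(1+v(s)\big)+s\,v(s)\Big)\le A_1\big(4v(s)+\theta\big).$$
If $v(s/2)\ge\theta$, the left side is at least $5A_1\theta$ by (5.2). Thus, for all $s\le s_0$,
$$v(s/2)\ge\theta\quad\Longrightarrow\quad v(s)\ge\theta .$$

Since $\theta<\omega_n$, we have $v(2^{-k}s_0)\ge\theta$ for some large $k$. Applying the implication $k$ times gives $v(s_0)\ge\theta$. Hence $|B_0(x,1)|_0\ge\theta s_0^n$, and this number depends only on $n$ and $Y$. ∎

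### Proof of Theorem A

For $t\le T/2$ the metrics are uniformly equivalent to $g(0)$. So $|B_t(x,r)|_t\ge c(g(0),T)\,r^n$ for all $x$ and all $r\le\sqrt T$.

For $t\ge T/2$, put $r'=r/\sqrt8$. Then $4r'^2\le T/2\le t$ and $R(x,t)\le r'^{-2}$. By (Q1) and Theorem 5.4,
$$|B_t(x,r)|_t\ge|B_t(x,r')|_t\ge8^{-n/2}\kappa(n,Y_0)\,r^n .\qquad∎$$

## 6. Two consequences

Let $g(t)$, $\kappa$ and $A$ be as in Theorems A and B. Noncollapsing under a curvature bound on the whole ball shows that small total volume forces the *maximum* of $R$ to be large. Theorem A gives the same conclusion for the *minimum*.

**Corollary 6.1.** *If $|M|_t<\kappa T^{n/2}$, then*
$$\min_MR(\cdot,t)\ge\big(\kappa/|M|_t\big)^{2/n}.$$
*In particular, if the volume tends to zero as $t\to T$, then $R\to+\infty$ uniformly on $M$.*

*Proof.* If $(|M|_t/\kappa)^{1/n}<r\le\sqrt T$, then every ball of radius $r$ has volume less than $\kappa r^n$. By Theorem A, $R(\cdot,t)>r^{-2}$ everywhere. Let $r$ decrease to $(|M|_t/\kappa)^{1/n}$. ∎

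The next statement strengthens the noncollapsing conclusion of [P, Corollary 4.2].

**Corollary 6.2.** *Let $(N,h)$ be a complete smooth pointed limit of $(M,\lambda_kg(t_k),x_k)$, where $\lambda_k\to\infty$. Then $R_h\ge0$, and every compact smooth domain $\Omega\subset N$ satisfies*
$$|\Omega|^{\frac{n-1}n}\le A\Big(|\partial\Omega|+\int_\Omega\sqrt{R_h}\,dV_h\Big).$$
*Moreover, $|B(x,r)|\ge\kappa r^n$ whenever $R_h(x)\,r^2\le1$.*

*Proof.* The rescaled scalar curvatures are at least $\lambda_k^{-1}\min R(\cdot,0)$, so $R_h\ge0$. Under rescaling, the term $1$ in the integrand of Theorem B becomes $\lambda_k^{-1/2}$, and it disappears in the limit. The restriction on the radius in Theorem A becomes $r\le\sqrt{\lambda_kT}$. So the volume bound passes to the limit when $R_h(x)r^2<1$. The case of equality follows by approximating $r$ from below. ∎
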